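\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,url}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}.\ }
\allowdisplaybreaks

\title[Piecewise smoothness for Burgers--Hilbert]{Global piecewise smoothness and generic finiteness of shocks for the Burgers--Hilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the global structure of entropy solutions to the Burgers--Hilbert equation $u_t+(u^2/2)_x=\HH[u]$ with smooth initial data. Away from a closed set of times of Hausdorff dimension zero, every such solution is smooth outside finitely many shock curves. For a residual set of data there are no exceptional times, and the solution has finitely many shock curves on every bounded time interval. This extends Schaeffer's regularity theorem to an equation whose source is nonlocal and unbounded at every shock. The data may be large. The proof combines action-minimizing characteristics with a relative entropy estimate that has a singular weight.
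\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem for the Burgers--Hilbert equation,
\begin{equation}\label{BH}
\begin{cases}
\partial_tu+\partial_x(u^2/2)=\HH[u],& x\in\R,\ t>0,\\
u(x,0)=u_0(x),
\end{cases}
\qquad
\HH[u](x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{u(y)}{x-y}\,dy .
\end{equation}
The datum belongs to the Fr\'echet space $H^\infty=\bigcap_kH^k(\R)$. An \emph{entropy solution} is a function $u\in C([0,\infty);L^2(\R))$ with $u(0)=u_0$ which satisfies, for every $c\in\R$ and in the sense of distributions,
\[
\partial_t|u-c|+\partial_x\big(\operatorname{sgn}(u-c)\,(u^2-c^2)/2\big)\le\operatorname{sgn}(u-c)\,\HH[u].
\]
Entropy solutions exist globally (Bressan and Nguyen \cite{BN}) and are unique (De Nitti \cite{DN}). We call $u$ \emph{smooth} on an open subset of space-time if all of its $x$-derivatives are continuous there. The equation then makes it $C^1$ in $t$.

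\begin{definition}\label{def:pw}
The solution $u$ is \emph{piecewise smooth} on $[t',t'']$ if there are finitely many Lipschitz curves $\sigma_i:[t_i,t'']\to\R$, with $t'\le t_i\le t''$, such that:
\begin{itemize}
\item $u$ is smooth on the complement of their graphs in $\R\times[t',t'']$;
\item for $t>t_i$ the one-sided limits exist and $u(\sigma_i(t)-,t)>u(\sigma_i(t)+,t)$;
\item two curves which meet coincide at all later times.
\end{itemize}
\end{definition}

Biello and Hunter \cite{BiH} showed that \eqref{BH} is an effective equation for waves on a vorticity front. Small solutions have an enhanced lifespan \cite{HI}, but singularities do form \cite{CCG}, and Yang \cite{Y} described the formation of a first shock. What is known about the shape of a solution containing shocks is local in time, and starts from data that already have the expected shape. Bressan and Zhang \cite{BZ} constructed solutions with one shock, on both sides of which $u$ contains a term $\frac2\pi|x|\log|x|$. Krupa and Vasseur \cite{KV} proved that these solutions are unique and stable in a large class of weak solutions. Bressan, Galtung, Grunert and Nguyen \cite{BGGN} treated the interaction of two shocks. These works leave open whether a solution issued from smooth data is of this kind at later times, and even whether it is smooth anywhere once it has broken.

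Without the source, the answer is a theorem of Schaeffer \cite{S}: for a convex scalar law, generic smooth data produce finitely many shock curves. Dafermos \cite{D} developed the corresponding structure theory by means of generalized characteristics. Schaeffer's theorem is fragile, and it fails for systems \cite{CS}. We show that it holds for \eqref{BH}, together with a partial regularity theorem for all smooth data.

\begin{theorem}[Main theorem -- piecewise smoothness of entropy solutions]\label{main}
Let $u$ be the entropy solution of \eqref{BH} with datum $u_0\in H^\infty$.
\begin{enumerate}
\item[(i)] For every $u_0$ and every $T>0$ there is a closed subset $E$ of $[0,T)$, of Hausdorff dimension zero, such that $u$ is piecewise smooth on every compact interval contained in $[0,T)\setminus E$.
\item[(ii)] There is a countable intersection $\mathcal G$ of open dense subsets of $H^\infty$ such that, for $u_0\in\mathcal G$, the solution is piecewise smooth on $[0,T]$ for every $T>0$.
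\end{enumerate}
\end{theorem}

\begin{remark}\hfill
\begin{itemize}
\item Nothing is assumed about the size of the data, the strength of the shocks or the way they interact. The proof also shows that a shock never disappears.
\item Smoothness up to a shock cannot be expected, in view of the logarithmic term in \cite{BZ}.
\item For the Burgers equation, some smooth data produce infinitely many shocks \cite{S}. We do not construct such an example for \eqref{BH}.
\item We construct an entropy solution with the stated properties. The uniqueness theorem of \cite{DN} is used only to identify it with $u$.
\end{itemize}
\end{remark}

There are two difficulties. First, each shock makes $\HH[u]$ unbounded nearby, and this may create further shocks. One has to exclude a cascade of ever smaller shocks which reaches a characteristic in finite time and leaves it singular without absorbing it. Singular characteristics do exist for rough data: the highest periodic travelling wave has a cusp of this type \cite{DG}. Second, the usual proof of genericity applies Sard's theorem to a family of solutions, and we have no differentiable dependence on the data.

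For the first difficulty, we prove that $u$ is log-Lipschitz at every characteristic that minimizes the action. The proof is an exchange argument of the kind used in Mather's crossing lemma \cite{M}. We then follow an idea of \cite{KV} and estimate a relative entropy in the frame of a characteristic. Our reference function is the tangent line of $u$, and the entropy carries the weight $h^{-4}$, where $h$ is the distance to the characteristic. The Hilbert transform is bounded for this weight, and the logarithm closes the estimate as in Yudovich's theory \cite{Yu}.

For the second difficulty, we attach an order to each point where characteristics focus. Points of shock formation can accumulate only at a point of infinite order. We then show that adding a single small wave of high frequency to the datum rules out all points of infinite order. Only a priori estimates on one solution are needed.

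The paper is organized as follows. Section~\ref{sec:tech} introduces a regularized problem and states the technical lemmas. Section~\ref{sec:struct} proves the estimates along a minimizing characteristic. Section~\ref{sec:prop} removes the regularization, and Section~\ref{sec:proof} proves Theorem~\ref{main}. Three routine proofs are deferred to the appendix.

\section{Technical Lemmas}\label{sec:tech}

Fix $T\ge1$. Unless stated otherwise, $C$ denotes constants depending only on $T$ and on an upper bound for $\|u_0\|_{H^3}$. We write $\|\cdot\|$ for the $L^2$ norm, and
\[
L(h)=\log(2+1/|h|).
\]
Let $\phi$ be a smooth even probability density supported in $[-1,1]$. For $0<\eps\le1$ put $\HH_\eps=\phi_\eps*\HH$, and put $\HH_0=\HH$. The operator $\HH_\eps$ is skew-adjoint and has norm at most one on $L^2$. Its kernel $\kappa_\eps$ is odd, with $|\kappa_\eps^{(j)}(x)|\le C_j|x|^{-1-j}$. Until Section~\ref{sec:prop}, $u$ denotes a solution of
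\begin{equation}\label{reg}
u_t+(u^2/2)_x=f,\qquad f=\HH_\eps[u],\qquad u(0)=u_0 .
\end{equation}
All constants are independent of $\eps$.

\begin{lemma}[Regularized problem]\label{lem:reg}
For $\eps>0$, \eqref{reg} has a bounded entropy solution on $[0,T]$ with $\|u(t)\|\le\|u_0\|$. It is smooth, with $|u_x|\le C$, on an interval $[0,t_*]$ with $1/C\le t_*\le1$.
\end{lemma}

For $\eps>0$ the source is smooth in $x$, so the classical variational theory applies (see \cite[Chapter 6]{CaS} and \cite{D}). We have $u=\Psi_x$, where $\Psi$ is the value function for the action $\int(\dot\gamma^2/2+F(\gamma,t))\,dt$, with $F_x=f$ and initial cost $\int_0^xu_0$. Every minimizer is one of the curves $X(a,\cdot)$ defined by
\[
\ddot X=f(X,t),\qquad X(a,0)=a,\qquad \dot X(a,0)=u_0(a).
\]
Let $\tau(a)\in[t_*,T]$ be the last time up to which $X(a,\cdot)$ is minimizing. The label $a$ is \emph{alive} at time $t$ if $t\le\tau(a)$. The point $(X(a,t),t)$ is \emph{regular} if $t<\tau(a)$. Put $J=\partial_aX$. For labels alive at $t$, put
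\[
d(a,a',t)=\frac{X(a',t)-X(a,t)}{a'-a},\qquad d(a,a,t)=J(a,t).
\]
We use the following classical facts, which need no differentiability of $f$ in $t$.
\begin{enumerate}
\item[(P1)] $X(\cdot,t)$ is a nondecreasing map of the labels alive at $t$ onto $\R$.
\item[(P2)] A regular point is reached by exactly one living label. There $J>0$, $u$ is smooth nearby, $\dot X=u$ and $\ddot X=f$.
\item[(P3)] If $t=\tau(a)<T$, then $d(a,a',t)=0$ for some $a'$ alive at $t$, possibly $a'=a$.
\end{enumerate}
Moreover, each one-sided limit $u(x\pm,t)$ is the velocity of a minimizer ending at $(x,t)$. Pointwise bounds on $u$ refer to both limits.

Along a characteristic $\gamma=X(a,\cdot)$, and for $t<\tau(a)$, we write
\begin{gather*}
s=\tau(a)-t,\qquad m=u_x(\gamma,t),\qquad n=f_x(\gamma,t),\\
r(h)=u(\gamma+h,t)-u(\gamma,t)-mh,\qquad \tilde r(h)=f(\gamma+h,t)-f(\gamma,t)-nh .
\end{gather*}
Then $\dot J=mJ$, $\ddot J=nJ$ and $\dot m=n-m^2$. Hence $r$ is an entropy solution of
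\begin{equation}\label{eq:r}
r_t+(mhr+r^2/2)_h=\tilde r .
\end{equation}
The rescaled remainders $w(y,t)=Jr(Jy,t)$ and $\tilde w(y,t)=J\tilde r(Jy,t)$ satisfy
\begin{equation}\label{eq:w}
w_t+J^{-2}ww_y=\tilde w,\qquad \partial_y^k\tilde w=\HH_{\eps/J}[\partial_y^kw]\quad(k\ge2).
\end{equation}

\begin{lemma}[The Hilbert transform and Taylor remainders]\label{lem:rem}
At a regular point, $\|\tilde r/h^2\|\le C\|r/h^2\|$.
\end{lemma}

\begin{lemma}[Local energy estimate]\label{lem:energy}
Let $\eps\ge0$ and $k\ge2$. Suppose that $w$ is smooth and $J^{-2}|w_y|\le b(t)$ for $|y|\le\lambda(t)$, where $\dot\lambda\le-b\lambda$. Let $\bar w$ be zero or, if $\eps=0$, a plane wave solving $\bar w_t=\HH[\bar w]$. Put $v=w-\bar w$ and $\chi=(1-y^2/\lambda^2)_+^{k+2}$. Then
\begin{equation}\label{energy}
\frac d{dt}\|\chi\partial_y^kv\|\le C_kb\Big(\|\chi\partial_y^kv\|+\|\chi\partial_y^k\bar w\|+\lambda\|\chi\partial_y^{k+1}\bar w\|+bJ^2\lambda^{\frac32-k}\Big)+\mathcal C,
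\end{equation}
where $\mathcal C=\|[\chi,\HH_{\eps/J}]\partial_y^kv\|_{L^2(-\lambda,\lambda)}$. If $|v|\le B(|y|+\lambda)$ on $\R$, then
\[
\mathcal C\le C_kB\lambda^{\frac32-k}\quad(\eps=0),\qquad
\mathcal C\le C_{k,\lambda}\big(B+\|v\|_{H^{k-1}(-2\lambda,2\lambda)}\big)\quad(\eps>0).
\]
\end{lemma}

These three lemmas are proved in the appendix. The next one says that a mildly singular force bends characteristics very little.

\begin{lemma}[An ODE estimate]\label{lem:ode}
Let $\theta=t_2-t_1\le T$, and suppose that $|\ddot d(t)|\le C|d(t)|\,L(t_2-t)/(t_2-t)$ on $[t_1,t_2)$. Then, for $t_1\le t\le t'<t_2$,
\begin{gather}
\sup|d|\le C\big(|d(t_1)|+\theta|\dot d(t_1)|\big),\label{ode1}\\
|d(t)-d(t_1)-(t-t_1)\dot d(t_1)|\le C\theta L(\theta)\sup|d|,\label{ode2}\\
\frac{|d(t)|}{t_2-t}\le C\Big(\frac{|d(t')|}{t_2-t'}+|\dot d(t')|\Big).\label{ode3}
\end{gather}
\end{lemma}

\begin{proof}
By Taylor's formula, the left side of \eqref{ode2} is at most $C\int_{t_1}^tL(t_2-\sigma)|d(\sigma)|\,d\sigma$. Since $L$ is integrable, Gronwall's lemma gives \eqref{ode1} and \eqref{ode2}. Taylor's formula at $t'$ shows that $D(t)=|d(t)|/(t_2-t)$ satisfies $D(t)\le D(t')+|\dot d(t')|+C\int_t^{t'}L(t_2-\sigma)D(\sigma)\,d\sigma$. This gives \eqref{ode3}.
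\end{proof}

\section{Structural lemmas on minimizing characteristics}\label{sec:struct}

In this section $\eps>0$. Put $M(h,s)=L(h)+1/s$.

\begin{lemma}[Log-Lipschitz bound at a minimizer]\label{lem:loglip}
We have $|u|\le C$. Along every characteristic, $|\ddot\gamma|\le CL(s)$ and
\begin{equation}\label{loglip}
|u(\gamma+h,t)-\dot\gamma|\le C|h|\,M(h,s)\qquad\text{for all }h.
\end{equation}
If a second minimizer $\eta$ has remaining time $s'$ and $D=|\eta-\gamma|\le1$, then
\begin{equation}\label{force}
|f(\eta,t)-f(\gamma,t)|\le CD\,M(D,s)\big(L(D)+L(s')\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal K\ge2$ be the least constant which can replace $C$ in \eqref{loglip}, for all characteristics at once. It is finite for each $\eps$. Indeed, Step 2 below, with the bound $|f_x|\le C_\eps$ in place of Step 1, shows that the left side of \eqref{loglip} is at most $C_\eps|h|/s$. We prove that $\mathcal K\le C$.

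\step{Step 1} Let $v(y)=u(\gamma+y,t)-\dot\gamma$. Split the integral defining $f(\gamma,t)$ at $|y|=s/\mathcal K$. Use the oddness of $\kappa_\eps$ inside and the $L^2$ bound outside. This gives $|\ddot\gamma|\le C(\mathcal K/s)^{1/2}$, and so $|u|\le C\mathcal K^{1/2}$.

Next, for $\eta=\gamma+D$,
\[
f(\eta,t)-f(\gamma,t)=\int\big(\kappa_\eps(D-y)-\kappa_\eps(-y)\big)v(y)\,dy .
\]
For $|y|\ge2D$ the kernel is at most $CD/y^2$, and this region contributes at most $C\mathcal KD\,M(D,s)L(D)$. For $|y|\le2D$ we have $|v|\le C\mathcal KD\,M(D,s)$, and the term $\kappa_\eps(-y)v$ contributes at most the same amount. Split the term $\kappa_\eps(D-y)v$ at $|y-D|=\ell$, where $\ell=D\min(s',1/2)$. The outer part is at most $C\mathcal KD\,M(D,s)L(s')$. In the inner part we subtract $v(D)$ and use the definition of $\mathcal K$ at $\eta$, which gives $C\mathcal K\ell M(\ell,s')\le C\mathcal KDL(D)$. Thus \eqref{force} holds with constant $C\mathcal K$.

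The same splitting, with the $L^2$ bound for $\HH_\eps$ applied to the local part, gives
\begin{equation}\label{pot}
\int_{-7h}^{7h}|f(\gamma+y,t)-f(\gamma,t)|\,dy\le C\mathcal Kh^2M(h,s)L(h),\qquad 0<h\le1/10.
\end{equation}

\step{Step 2} Suppose that $\mathcal K$ is large. Below, $o(1)$ denotes quantities bounded by $C\mathcal K^{-1}\log\mathcal K$. Choose $\gamma,t,h$ with
\[
|u(\gamma+h,t)-\dot\gamma|=\Lambda|h|,\qquad \mathcal KM/2\le\Lambda\le\mathcal KM,\qquad M=M(h,s).
\]
By Lemma~\ref{lem:reg} and Step 1, $t\ge t_*$ and $|h|\le1/10$. The two signs of $h$ are treated alike, so let $h>0$. Put $\theta=5/\Lambda$, so that $\theta\le\min(s/2,t_*)$. Let $\eta$ be the minimizer ending at $(\gamma(t)+h,t)$ with the velocity in question. Then $D=\eta-\gamma$ is positive on $[t-\theta,t]$ by (P2), and $\dot D(t)=\pm\Lambda h$.

Going backward from $t$, as long as $D\le10h$, Step 1 shows that $\dot D$ varies by at most
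\[
C\mathcal KhM\theta\big(L(h)+L(\theta)\big)=o(1)\,\Lambda h .
\]
If $\dot D(t)=\Lambda h$, then $D$ vanishes somewhere in $[t-\theta,t]$, which is impossible. Hence $\dot D(t)=-\Lambda h$, and $D(t-\theta)=(6+o(1))h$.

The action of a curve $\gamma+y(\cdot)$ exceeds that of $\gamma$ by
\[
[\dot\gamma y]+\int\Big(\frac{\dot y^2}2+\int_0^y\big(f(\gamma+y',t')-f(\gamma,t')\big)\,dy'\Big)dt'.
\]
For $|y|\le7h$ and times in $[t-\theta,t+\theta]$, the last term contributes $o(1)h^2/\theta$, by \eqref{pot}. Now exchange the starting points of $\eta|_{[t-\theta,t]}$ and $\gamma|_{[t-\theta,t+\theta]}$. That is, join $\gamma(t-\theta)$ to $\eta(t)$, and $\eta(t-\theta)$ to $\gamma(t+\theta)$, by curves for which $y$ is affine in time. The action of a minimizer equals the increment of $\Psi$ along it, and the action of any other curve is at least that increment. So the exchange cannot decrease the total action. The boundary terms cancel, and we obtain
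\[
\frac{25h^2}{2\theta}\le\frac{h^2}{2\theta}+\frac{36h^2}{4\theta}+o(1)\frac{h^2}\theta .
\]
This is false for large $\mathcal K$. Hence $\mathcal K\le C$.

Finally, splitting the integral for $f(\gamma,t)$ at $|y|=s$ and $|y|=T$ gives $|\ddot\gamma|\le CL(s)$.
\end{proof}

\begin{lemma}[A one-sided bound]\label{lem:one}
For $0<h\le1$ we have $u(x+h,t)-u(x,t)\le ChL(h)^2$.
\end{lemma}

\begin{proof}
Let $\sigma>0$ be the left side and $\theta=2h/\sigma$. We may assume $\theta\le t_*\le t$. Let $D$ be the distance between the two minimizers. At time $t-s'$, if $D\le h$, Lemma~\ref{lem:loglip} gives
\[
|\ddot D|\le C\min\big\{L(s'),\ hM(h,s')(L(h)+L(s'))\big\}.
\]
Use the first bound for $s'\le h$ and the second for $s'\ge h$. The integral in $s'$ is at most $C_1hL(h)^2$. If $\sigma>2C_1hL(h)^2$, then $\dot D\ge\sigma/2$ as we go backward, so the minimizers meet in $[t-\theta,t)$. This contradicts (P2).
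\end{proof}

\begin{lemma}[Relative entropy along a minimizer]\label{lem:rel}
There is an exponent $\nu\ge1$, bounded by $C$, with the following properties. Along every characteristic,
\begin{equation}\label{lip}
|u(\gamma+h,t)-\dot\gamma|\le C|h|/s\qquad\text{for all }h .
\end{equation}
If $\tau(a),\tau(a')\ge t+s$ and $h=X(a',t)-X(a,t)$, then
\begin{gather}
|m(a',t)-m(a,t)|+|r(h)/h|\le Cs^{-\nu}|h|^{1/2},\label{whit}\\
|\ddot d(a,a',t)|\le C\,d(a,a',t)\,L(s)/s .\label{F}
\end{gather}
\end{lemma}

\begin{proof}
Define
\[
Q(t)=\int\frac{r(h)^2}{h^4}\,dh,\qquad q=\log(2+Q),\qquad h_0=(2+Q)^{-2}.
\]
By (P2), $Q$ is finite for $t<\tau(a)$. By Hardy's inequality, $Q(0)\le C$.

\step{Step 1} We show that
\begin{equation}\label{rq}
|m|+\sup_h|r(h)/h|\le C(q+1/s).
\end{equation}
The mean of $|r/h|$ over $[h_0,2h_0]$ is at most $C(h_0Q)^{1/2}\le C$. Together with \eqref{loglip}, this bounds $m$, and also $r/h$ for $|h|\ge h_0$.

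Suppose that $|h|<h_0$ and $|r(h)|=\Lambda|h|$, where $\Lambda$ is a large multiple of $q+1/s$. By Lemma~\ref{lem:one}, $|r|\ge\Lambda|h|/2$ on an interval of length $|h|/(CL(h)^2)$ adjacent to $h$. This interval lies to the left of $h$ if $r(h)>0$, and to the right otherwise. Hence
\[
Q\ge\frac{\Lambda^2}{C|h|L(h)^2}\ge\frac{\Lambda^2}{C|h|^{1/2}}\ge\frac{\Lambda^2}C(2+Q),
\]
which is absurd. This proves \eqref{rq}.

\step{Step 2} Multiply the inequality for the entropy $r^2$ in \eqref{eq:r} by $h^{-4}$. There are no boundary terms, because $r=O(h^2)$ at zero and $r=O(|h|)$ at infinity. We obtain
\[
\dot Q\le-5mQ-\frac83\int\frac{r^3}{h^5}\,dh+2\int\frac{r\tilde r}{h^4}\,dh\le C(q+1/s)Q,
\]
by \eqref{rq} and Lemma~\ref{lem:rem}. Thus $\dot q\le C(q+1/s)$, and $q\le CL(s)$. So $Q\le Cs^{-2\nu}$ for some $\nu$, and \eqref{lip} follows from \eqref{rq}.

Since $\kappa_\eps'$ is even and has integral zero,
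\[
|n|\le C\int_{|h|\le h_0}\frac{|r|}{h^2}\,dh+C\int_{|h|\ge h_0}\frac{|u(\gamma+h,t)-\dot\gamma|}{h^2}\,dh\le\frac{CL(s)}s .
\]
This is \eqref{F} for $a'=a$.

\step{Step 3} On the interval between two characteristics, the tangent lines of $u$ at its two ends are each within $Cs^{-\nu}h^2$ of $u$ in $L^2$. Their difference is affine, so \eqref{whit} follows. By Lemma~\ref{lem:rem}, the same argument gives $|\tilde r(h)|\le Cs^{-\nu}|h|^{3/2}$. This and the bound on $n$ prove \eqref{F} for $|h|\le\min(1,s^{2\nu})$. For larger $|h|$, \eqref{F} follows from \eqref{force} and from $|\ddot\gamma|\le CL(s)$.
\end{proof}

\begin{lemma}[Regular tubes]\label{lem:tube}
We have $0\le d\le C$, and $d$ is $1/2$-H\"older in $t$ with constant $C$. If $s=\tau(a)-t>0$ and $a'$ is alive at $t$, then
\begin{equation}\label{back}
|a'-a|\le C|X(a',t)-X(a,t)|/s,\qquad J(a,t)\ge s/C .
\end{equation}
Moreover $|\tau(a)-\tau(a')|\le C|a-a'|^{1/(2\nu)}$. All points $\gamma(t)+h$ with $|h|\le s^{2\nu+1}/C$ are regular, with remaining time at least $s/2$, and there
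\begin{equation}\label{tube}
|u_x-m|\le Cs^{-\nu}|h|^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $d$ follows from \eqref{F} and \eqref{ode1}. Integrating \eqref{F} gives $|\dot d|\le CL(s)^2$, and hence the H\"older bound.

Let $h=X(a',t)-X(a,t)$. By \eqref{lip}, on $[t-s,t]\cap[0,T]$ the two characteristics stay within $C|h|$ of each other, with relative velocity at most $C|h|/s$. If $t\le s$, this proves the first part of \eqref{back}. Otherwise we apply \eqref{ode3} with $t_2=t$ and $t'=t-s$. Letting $a'\to a$ gives the bound on $J$.

Now let $\tau(a')=t<\tau(a)=t+s$. By (P3), $d=d(a',a'',\cdot)$ vanishes at $t$ for some $a''$. Put $\theta=cs$, with $c$ small. At time $t-\theta$, both $X(a',\cdot)$ and $X(a'',\cdot)$ are within $C|h|$ of $\gamma$. So \eqref{lip} and \eqref{whit} give
\[
\theta|\dot d(t-\theta)|\le\big(Cc+C\theta^{1-\nu}|h|^{1/2}\big)d(t-\theta).
\]
If $|h|$ were a sufficiently small multiple of $s^{2\nu}$, then \eqref{ode1} and \eqref{ode2} would give $d(t)\ge d(t-\theta)/2>0$. Therefore $s^{2\nu}\le C|h|\le C|a-a'|$, which is the bound on $\tau$. The last assertion follows from this bound, (P1), \eqref{back} and \eqref{whit}.
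\end{proof}

\section{Characteristics of the entropy solution}\label{sec:prop}

\begin{proposition}[Main proposition -- regularity up to the absorption time]\label{prop}
Let $u$ be the entropy solution of \eqref{BH}, and let $f=\HH[u]$. There are a continuous function $\tau:\R\to[t_*,T]$, equal to $T$ outside a bounded set, and a map $X$ on $\{0\le t\le\tau(a)\}$ with $X(a,0)=a$, such that \emph{(P1)--(P3)} hold. We have $|u|\le C$ and $|\ddot\gamma|\le CL(s)$, and the conclusions of Lemmas~\ref{lem:one}, \ref{lem:rel} and \ref{lem:tube} hold. The functions $X$, $\dot X$ and $d$ are continuous on their closed domains.
\end{proposition}

\begin{proof}
We write $u^\eps$, $X^\eps$, $\tau^\eps$, $d^\eps$ for the regularized objects.

\step{Step 1} By Lemmas~\ref{lem:loglip} and \ref{lem:one} and the equation, a subsequence of $u^\eps$ converges in $C([0,T];L^2_{\rm loc})$. The sources converge weakly in $L^2$, so the limit $u$ satisfies the entropy inequalities.

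Let $\psi_R=\min\{1,(\log|x|/\log R-1)_+\}$. Then $\|\psi_R\|_{BMO}\le C/\log R$. The commutator theorem $\|[\psi,\HH]\|_{L^2\to L^2}\le C\|\psi\|_{BMO}$ of \cite{CRW} and the inequality for the entropy $u^2$ give
\[
\|\psi_Ru(t)\|^2\le\|\psi_Ru_0\|^2+C/\log R .
\]
Hence $u\in C([0,T];L^2)$, and $u$ is the entropy solution of \eqref{BH}.

\step{Step 2} On $\{s\ge\theta\}$, Lemma~\ref{lem:tube} provides a tube about each characteristic on which $u^\eps$ is Lipschitz. The width of the tube, the Lipschitz constant and $J^{\pm1}$ are controlled in terms of $\theta$. We apply Lemma~\ref{lem:energy} inductively in $k$, narrowing the tube at each step. This bounds every $x$-derivative of $u^\eps$ near the characteristic, uniformly in $\eps$. The same is then true of $\HH_\eps[u^\eps]$.

Along a further subsequence, $\tau^\eps\to\tau$ locally uniformly. Also $X^\eps$ converges, with all its $a$-derivatives, locally uniformly on $\{t<\tau(a)\}$. The curves $X^\eps$, $\dot X^\eps$ and $d^\eps$ have uniform moduli of continuity in $t$, up to the endpoint. Therefore their limits extend continuously to the closed domains, and $X^\eps$ and $d^\eps$ converge along any convergent sequence of living labels and times. Thus (P1), (P3) and all the estimates pass to the limit. Property (P2) follows from \eqref{back} and the interior bounds.

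\step{Step 3} Suppose that $|a_j|\to\infty$ and $\tau(a_j)<T$, and choose $a_j'$ by (P3). Since $u\in C([0,T];L^2)$ satisfies Lemma~\ref{lem:one}, it tends to zero as $|x|\to\infty$, uniformly in $t$. So the distance between the two characteristics tends to zero uniformly. Fix $\theta>0$. By \eqref{tube} and the smallness of $u$, the derivative $u_x$ tends to zero between them, uniformly for $t\le\tau(a_j)-\theta$. Hence $d(a_j,a_j',\tau(a_j)-\theta)\to1$. But this quantity is at most $C\theta^{1/2}$, by Lemma~\ref{lem:tube}. For small $\theta$ this is a contradiction.
\end{proof}

\section{Proof of the main theorem (Theorem~\ref{main})}\label{sec:proof}

From now on $\eps=0$, and we use the objects of Proposition~\ref{prop}.

\subsection{The order of a focusing label: Induction}

We say that $a_0$ \emph{focuses} if $t_0=\tau(a_0)<T$ and $J(a_0,t_0)=0$. Fix such a label, and write $\gamma=X(a_0,\cdot)$, $J_0=J(a_0,\cdot)$ and $s=t_0-t$. From $|\dot J_0|\le CL(s)^2$ we get $J_0\le CsL(s)^2$. Then \eqref{F} shows that $\ddot J_0$ is integrable. With \eqref{back} and \eqref{lip}, this gives
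\begin{equation}\label{Jw}
s/C\le J_0\le Cs,\qquad |\dot J_0|\le C,\qquad |\ddot J_0|\le CL(s),\qquad |w(y,t)|\le Cs|y| .
\end{equation}
For the neighboring labels, put
\[
y(a,t)=\frac{X(a,t)-\gamma}{J_0},\qquad z(a,t)=w(y(a,t),t)=J_0(\dot X-\dot\gamma)-\dot J_0(X-\gamma).
\]
Then $\dot y=J_0^{-2}w(y,t)$ and $\dot z=\tilde w(y,t)$. Both $z$ and $\partial_az$ vanish at $a_0$.

We fix a frequency $\mu\ge1$, which will equal $1$ except in Section~\ref{sec:gen}. For $\rho>0$ put
\[
\lambda=s^\rho/\mu,\qquad A_k=\max_{2\le j\le k}\mu^{1-j}\|\partial_x^ju_0\|_{L^\infty}.
\]
We call $\rho$ \emph{admissible} if there are $C,\delta>0$ such that, for all $t<t_0$, the points $|y|\le\lambda/C$ are regular and $|w_y|\le Cs^{1+\delta}$ there. By Lemma~\ref{lem:tube}, $\rho=2\nu$ is admissible. In the next two lemmas, the constants may also depend on $p$, on the exponents, on the constants of admissibility and on an upper bound for $A_{p+3}$. They do not otherwise depend on $a_0$ or $\mu$.

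\begin{lemma}\label{lem:der}
Let $p\ge1$ be an integer, and let $\rho\ge1/p$ be admissible. For $|y|\le\lambda/C$, $|a-a_0|\le\lambda/C$ and $1\le j\le p+2$,
\[
|\partial_y^jw|+|\partial_a^j\dot z|\le Cs\lambda^{1-j},\qquad |\partial_a^jy|\le C\lambda^{1-j},\qquad \partial_ay\ge1/C .
\]
The same bounds hold for $t\ge t_1$ if the characteristics are labelled by their value of $y$ at a time $t_1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:energy} with $k=p+3$, $\bar w=0$ and $b=Cs^{\delta-1}$. The function $b$ is integrable, so we can use the radius $C^{-1}\lambda\exp(-\int_0^tb)$, which is comparable to $\lambda$. Since $\rho(k-3/2)>1$, we obtain
\[
\|\chi\partial_y^kw\|\le C\mu^{k-\frac32}+C\int_s^{t_0}(\sigma^\rho/\mu)^{\frac32-k}\,d\sigma\le Cs\lambda^{\frac32-k}.
\]
Interpolation with \eqref{Jw} gives the bounds on $\partial_y^jw$. The function $\tilde w$ satisfies the same bounds on a smaller interval. Indeed, for $j\ge2$ we split $w$ by a cutoff. We use the $H^k$ bound for the near part and \eqref{Jw} for the far part. For $j=1$ we use $\tilde w_y(0)=0$.

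The flow of $\dot y=J_0^{-2}w$ has $\partial_ay$ bounded above and below, because $b$ is integrable. For $j\ge2$, induction on $j$ gives $|\partial_t\partial_a^jy|\le b|\partial_a^jy|+Cs^{-1}\lambda^{1-j}$, and so $|\partial_a^jy|\le C\lambda^{1-j}$. The chain rule now bounds the derivatives of $\dot z=\tilde w(y,t)$.
\end{proof}

Integrating in time, we draw two conclusions for $2\le j\le p+2$. On $|a-a_0|\le\lambda/C$,
\begin{equation}\label{zj}
|\partial_a^jz|\le C\mu^{j-1}+Cs^2L(s)\lambda^{1-j}.
\end{equation}
If $\rho(j-1)<2$, then the last term can be dropped, the limit $\beta_j=\lim_{t\to t_0}\partial_a^jz(a_0,t)$ exists, and
\begin{equation}\label{beta}
|\partial_a^jz(a_0,t)-\beta_j|\le Cs^2\lambda^{1-j}.
\end{equation}

We also need a formula for characteristics after they leave this region. Fix a time $t_1=t_0-s_1$ and write $\lambda_1=s_1^\rho/\mu$. Let $a',a''$ be within $\lambda_1/C$ of $a_0$, and alive at $t\in[t_1,t_0]$. Let $Y$ and $Z$ be the difference quotients of $y(\cdot,t_1)$ and $z(\cdot,t_1)$ between them. For $d=d(a',a'',\cdot)$ we have, at time $t_1$,
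\[
d=J_0Y=O(s_1),\qquad \dot d=\dot J_0Y+Z/J_0=O(1).
\]
By \eqref{F}, \eqref{ode1}, \eqref{ode2} and \eqref{Jw},
\begin{equation}\label{transfer}
d(a',a'',t)=J_0(t)\,Y+\frac{t-t_1}{J_0(t_1)}\,Z+O\big(s_1^2L(s_1)\big),\qquad 1/C\le Y\le C.
\end{equation}

\begin{lemma}[Flatness widens the regular tube]\label{lem:flat}
Let $p\ge1$, and suppose that $\beta_2=\dots=\beta_p=0$ (no condition if $p=1$). Then every $\rho>1/p$ is admissible. In particular, $\beta_{p+1}$ is defined.
\end{lemma}

\begin{proof}
We prove the following claim.

\step{Claim} Under the same hypothesis, let $\rho$ be admissible, with $\rho\ge1/p$ and $\rho(p-1)<2$. Then every $\rho'>\max(\rho/2,1/p)$ is admissible.

\medskip
For $p=1$, the lemma follows by applying the claim finitely many times, starting from $2\nu$. For $p\ge2$, we argue by induction and apply the claim once, with $\rho$ slightly larger than $1/(p-1)$.

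To prove the claim, we may assume that $\rho'<\rho$ and that $s$ is small. Put $t=t_0-s$, and define $s_1>s$ by $s_1^\rho=s^{\rho'}$. Expand $\partial_az(\cdot,t_1)$ about $a_0$, using \eqref{beta} for $j\le p$ and \eqref{zj} for $j=p+1$. On the window $|a-a_0|\le\lambda_1/C$ this gives
\[
|\partial_az(a,t_1)|\le Cs_1^{\rho p}+Cs_1^2L(s_1)\le Cs^{1+\delta}
\]
for some $\delta>0$. Let $t_1\le t'\le t_0-s/2$. By \eqref{transfer}, any two labels of the window which are alive at $t'$ satisfy
\begin{equation}\label{pos}
d(a',a'',t')=J_0(t')\,Y+O(s^{1+\delta}).
\end{equation}
This is positive and comparable to $t_0-t'$.

Suppose that a label $a$ of the window has $\tau(a)=t'$ in this range, and let $a'$ be given by (P3). By \eqref{pos}, the common position of $a$ and $a'$ is within $C(t_0-t')|a-a_0|$ of $\gamma(t')$. So $|a'-a_0|\le C|a-a_0|$, by \eqref{back}. If $a$ belongs to a window smaller by a constant factor, then $a'$ belongs to the original window, and $d(a,a',t')=0$ contradicts \eqref{pos}.

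Hence all labels of the smaller window are alive at $t_0-s/2$. By \eqref{pos}, they have $\partial_ay\asymp1$ at time $t$, so they fill an interval $|y|\le\lambda_1/C$ of regular points. Along them, \eqref{F} and \eqref{pos} give
\[
|\partial_a\dot z|=J_0\,J(a,t')\,|n(a,t')-n(a_0,t')|\le C(t_0-t')L(t_0-t'),\qquad t_1\le t'\le t .
\]
So $|\partial_az(a,t)|\le Cs^{1+\delta}$, and the same bound holds for $w_y$. Since $\lambda_1=s^{\rho'}/\mu$, the claim is proved.
\end{proof}

The \emph{order} of a focusing label is the least $p$ with $\beta_{p+1}\ne0$, or $\infty$ if there is no such $p$. It does not depend on $\mu$. Let $\mathcal F$ be the set of focusing labels of order at least two. At $a_0$ we have $\partial_a^2z=J_0^3u_{xx}(\gamma,t)$. So \eqref{beta} gives, for every focusing label and every $1<\rho<2$,
\begin{equation}\label{Z}
|J^3u_{xx}(\gamma,t)-\beta_2|\le C_\rho s^{2-\rho}.
\end{equation}

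\begin{lemma}[Points of shock formation]\label{lem:F}\hfill
\begin{enumerate}
\item[(a)] $\mathcal F$ is closed in $\{\tau<T\}$. It contains every local minimum point of $\tau$ in that set, strict or not.
\item[(b)] Every label of finite order in $\mathcal F$ is isolated in $\mathcal F$.
\item[(c)] $\tau(\mathcal F)$ has Hausdorff dimension zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set of focusing labels is relatively closed, because $J$ is continuous. By \eqref{Z}, $\beta_2$ is continuous on it. So $\mathcal F$ is relatively closed.

Let $a_0$ be a local minimum point, so that all nearby labels are alive at $t_0$. By (P3) and (P1), either $J(a_0,t_0)=0$ or $X(\cdot,t_0)$ is constant on one side of $a_0$. By the continuity of $d$, the label $a_0$ focuses in both cases. Put $\Delta=|a-a_0|$, $s_1=\Delta^{3/4}$ and $\rho=5/4$, so that $\lambda_1\gg\Delta$. By \eqref{zj} and \eqref{beta}, $z(a,t_1)=\beta_2(a-a_0)^2/2+o(\Delta^2)$. Then \eqref{transfer} gives
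\[
d(a_0,a,t_0)=\frac{s_1}{2J_0(t_1)}\,\beta_2\,(a-a_0)+o(\Delta).
\]
The left side is nonnegative on both sides of $a_0$. Hence $\beta_2=0$.

(b) Let $a_0$ have order $p$, with $2\le p<\infty$. Let $a\in\mathcal F$, and suppose that $\Delta=|a-a_0|>0$ is small. Take $s_1=\Delta^{p-1/4}$ and $1/p<\rho<1/(p-1/4)$. Then $\lambda_1$ exceeds $\Delta$ by a negative power of $\Delta$. Also $\rho(p+1)<2$ and $s_1^2/\lambda_1\le\Delta^p$. By Taylor's formula, \eqref{zj} and \eqref{beta},
\[
\partial_az(a,t_1)=O(\Delta^p),\qquad \partial_a^2z(a,t_1)=\frac{\beta_{p+1}}{(p-1)!}(a-a_0)^{p-1}+O(\Delta^p).
\]
We have $\partial_a^2z=w_{yy}(\partial_ay)^2+w_y\,\partial_a^2y$. The last term is $O(\Delta^p/\lambda_1)=o(\Delta^{p-1})$. Therefore, at $(a,t_1)$,
\[
|J^3u_{xx}|=(\partial_ay)^3|w_{yy}|\ge c\,\Delta^{p-1}
\]
for some $c>0$ independent of $a$. On the other hand, $\tau(a)-t_1\le CJ(a,t_1)\le Cs_1$ by \eqref{back}. Since $a\in\mathcal F$, \eqref{Z} gives $|J^3u_{xx}|\le C_\alpha s_1^{\alpha}$ for every $\alpha<1$. Choosing $\alpha(p-1/4)>p-1$, we reach a contradiction for small $\Delta$.

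(c) By (b), there are only countably many labels of finite order in $\mathcal F$. At a label $a_0$ of infinite order, every $\rho>0$ is admissible, with constants independent of $a_0$. So the labels within $s^\rho/C_\rho$ of $a_0$ are alive at $t_0-s$. If $a$ and $a_0$ both have infinite order, it follows that $|\tau(a)-\tau(a_0)|\le C_\rho|a-a_0|^{1/\rho}$. The image of these labels under $\tau$ therefore has dimension at most $\rho$, for every $\rho>0$.
\end{proof}

\subsection{Proof of part (i)}\label{sec:i}

For $t<T$, the set $U_t=\{\tau<t\}$ is open and bounded. By Lemma~\ref{lem:F}(a), each of its components contains a point of $\mathcal F$. By (P1), the two endpoints of a component have the same position at time $t$. For $a\in U_t$, we define $X(a,t)$ to be that position.

The extended map $X(\cdot,t)$ is nondecreasing, and each curve $X(a,\cdot)$ is Lipschitz. Indeed, before time $t$ the curve is trapped between two characteristics which both arrive at $X(a,t)$. If two of these curves meet at time $t$, then by (P2) all labels between them have $\tau\le t$. So the two curves coincide afterwards.

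Let $a\in U_t$, and let $a_-<a_+$ be the extreme living labels arriving at $x=X(a,t)$. By the continuity of $\dot X$, the one-sided limits of $u$ exist, and $u(x\pm,t)=\dot X(a_\pm,t)$. The function $d=d(a_-,a_+,\cdot)$ is nonnegative and vanishes at $t$, so $\dot d(t)\le0$. If $\dot d(t)=0$, then \eqref{ode3} with $t'\to t$ gives $d(0)=0$, which is false. Hence $u(x-,t)>u(x+,t)$.

Suppose that $U_t$ has finitely many components. Then a label with $\tau=t$ is either an endpoint of a component or a local minimum point of $\tau$. In this case, therefore,
\begin{equation}\label{sing}
\text{the non-regular points at time $t$ are the points $X(a,t)$ with $a\in\mathcal F$, $\tau(a)\le t$.}
\end{equation}

Put $E=\tau(\mathcal F)$. By Lemma~\ref{lem:F}, it is closed in $[0,T)$ and has dimension zero. Suppose that $U_t$ has infinitely many components. Then they accumulate at some label. This label is a limit of points of $\mathcal F$ and also of points with $\tau=t$, so $t\in E$.

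Let $[t',t'']\subset[0,T)\setminus E$. For $t$ in this interval, every $a\in\mathcal F$ with $\tau(a)\le t$ belongs to $U_{t'}$. Choose one label $a_i$ in each of the finitely many components of $U_{t'}$. By \eqref{sing}, the curves $\sigma_i=X(a_i,\cdot)$ satisfy Definition~\ref{def:pw}. \qed

\subsection{Proof of part (ii)}\label{sec:gen}

For $R\in\mathbb N$, fix $\psi_R\in C_c^\infty(\R)$ equal to $1$ on $[-R-1,R+1]$.

\begin{lemma}[One fast oscillation excludes infinite order]\label{lem:wave}
Let $K\ge20$, $A$ and $R$ be positive integers, and put $k=200K$. There is $\mu_0=\mu_0(K,A,R)$ with the following property. If $\mu\ge\mu_0$, if $T\le R$ is an integer, and if
\begin{equation}\label{ball}
\big\|u_0-\mu^{-K}\psi_R\cos\mu x\big\|_{H^{6k}}<A,
\end{equation}
then no focusing label in $[-R,R]$ has infinite order.
\end{lemma}

\begin{proof}
Constants may now depend on $K$, $A$ and $R$, but not on $\mu$. By \eqref{ball}, $\|u_0\|_{H^3}\le C$ and $\|\partial_x^ju_0\|_{L^\infty}\le C(1+\mu^{j-K})$ for $j<6k$. Suppose that $a_0\in[-R,R]$ has infinite order. Put
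\[
s_1=\mu^{-3K/5},\qquad t_1=t_0-s_1 .
\]
We estimate the derivatives of $w$ at $(0,t_1)$ in two ways.

\step{Step 1} Use Lemmas~\ref{lem:der} and \ref{lem:flat} with frequency $\mu$, with $p=5k$ and with $\rho=1/(4k)$. Note that $A_{p+3}\le C$. Label the characteristics by their value of $y$ at time $t_1$. In this label, the derivatives of $z$ on $\gamma$ equal $\partial_y^jw(0,t_1)$ at time $t_1$. They tend to zero as $t\to t_0$, by the chain rule, because every $\beta_j$ vanishes. Hence
\begin{equation}\label{upper}
|\partial_y^jw(0,t_1)|\le C\int_0^{s_1}s\,(s^\rho/\mu)^{1-j}\,ds\le Cs_1^{7/4}\mu^{j-1}\le C\mu^{j-\frac{21}{20}K},\qquad j=k,\ k+1 .
\end{equation}

\step{Step 2} Use the same lemmas with frequency $1$, with $p=\lceil3K/4\rceil$ and with $\rho=7/(5K)$. The constants are again uniform, because $p+3\le K$. Thus $w$ is smooth and $|w_{yy}|\le Cs^{1-\rho}$ on $|y|\le s^\rho/C$. For $t\le t_1$, this interval contains $|y|\le\mu^{-0.84}/C$. On $|y|\le\mu^{-0.99}$ we therefore have
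\[
J_0^{-2}|w_y|\le b:=C\mu^{-0.99}s^{-1-\rho},\qquad \int_0^{t_1}b\,dt\le C\mu^{-0.15},\qquad bJ_0\le C .
\]
Apply Lemma~\ref{lem:energy} with
\[
\bar w=\mu^{-K}\cos\big(\mu(a_0+y)-t\big),\qquad \lambda=\mu^{-0.99}\exp\Big(-\int_0^tb\Big).
\]
At time zero, \eqref{ball} bounds $\|\chi\partial_y^jv\|$ by $C$. For $j=k,k+1,k+2$ we obtain, at time $t_1$,
\[
\|\chi\partial_y^jv\|\le C+C\mu^{-0.15}(\mu\lambda)\,\mu^{j-K}\lambda^{1/2}+C\lambda^{\frac32-j}\le C\mu^{j-K-\frac12-0.13}.
\]
Here we used $0.01j\ge2K$. The Sobolev inequality on an interval of length $1/\mu$ gives
\[
|\partial_y^jw(0,t_1)-\partial_y^j\bar w(0,t_1)|\le C\mu^{j-K-0.13},\qquad j=k,\ k+1 .
\]
For one of these two values of $j$, we have $|\partial_y^j\bar w(0,t_1)|\ge\mu^{j-K}/\sqrt2$. This contradicts \eqref{upper} when $\mu$ is large.
\end{proof}

Let $\mathcal U_R\subset H^\infty$ be the union of the sets \eqref{ball} over all $K\ge20$, all $A$ and all $\mu\ge\mu_0(K,A,R)$. It is open. To see that it is dense, fix $v_0\in H^\infty$ and a Sobolev index $j$. Choose $K>\max(j,20)$ and $A>\|v_0\|_{H^{6k}}$. Then $v_0+\mu^{-K}\psi_R\cos\mu x$ belongs to $\mathcal U_R$ for large $\mu$, and it converges to $v_0$ in $H^j$.

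Put $\mathcal G=\bigcap_R\mathcal U_R$. Let $u_0\in\mathcal G$, and let $T'<T$ with $T$ an integer. Choose $R\ge T$ with $\{\tau<T\}\subset[-R,R]$. By Lemma~\ref{lem:wave}, every point of $\mathcal F$ has finite order. By Lemma~\ref{lem:F}, the set $\mathcal F\cap\{\tau\le T'\}$ is compact and discrete, hence finite. So $U_t$ has finitely many components for every $t\le T'$, and \eqref{sing} holds. By Section~\ref{sec:i}, the curves $X(a,\cdot)|_{[\tau(a),T']}$, with $a$ in this finite set, satisfy Definition~\ref{def:pw} on $[0,T']$. This completes the proof of Theorem~\ref{main}. \qed

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:reg}}
Consider the convex set of functions $v$ with $\|v(t)\|\le e^t\|u_0\|$ on $[0,T]$, in the topology of $L^2_{\rm loc}$. For such $v$, the source $\HH_\eps[v]$ and all its $x$-derivatives are bounded. Let $\mathcal Sv$ be the Kruzhkov solution with this source and with datum $u_0$. It belongs to the same set, and it is bounded and one-sided Lipschitz, uniformly in $v$. Hence $\mathcal S$ is compact and continuous, and it has a fixed point by the Schauder--Tychonoff theorem. The $L^2$ bound follows from the skew-adjointness of $\HH_\eps$. For the same reason, the $H^k$ energy estimates are those of the Burgers equation. Together with weak-strong uniqueness, they give the statement on $[0,t_*]$. \qed

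\subsection{Proof of Lemma~\ref{lem:rem}}
Translate $\gamma$ to the origin, and put $G=r/h^2\in L^2$. The Fourier transform of $\HH[u]-h^2\HH[G]$ is supported at zero, so this function is a polynomial. It is affine, because $\HH[u]$ and $\HH[G]$ are in $L^2$. Convolution with $\phi_\eps$ preserves affine functions. So $\tilde r$ is the Taylor remainder of $g=\phi_\eps*(h^2\HH[G])$.

For $|h|\ge2\eps$ we have $|g|\le Ch^2\,\phi_\eps*|\HH[G]|$. For $|h|\le2\eps$ and $j\le2$ we have $|g^{(j)}|\le C\eps^{3/2-j}\|G\|$. These two bounds give $\|\tilde r/h^2\|\le C\|G\|$. \qed

\subsection{Proof of Lemma~\ref{lem:energy}}
Put $g=J^{-2}$. By \eqref{eq:w},
\[
(\partial_t+gw\partial_y)\partial_y^kv=\HH_{\eps/J}[\partial_y^kv]-gw\,\partial_y^{k+1}\bar w-g\,[\partial_y^k,w]w_y .
\]
Since $|gw|\le b|y|$ and $\dot\lambda\le-b\lambda$, we have $(\partial_t+gw\partial_y)\chi\le0$. Multiply by $\chi^2\partial_y^kv$ and integrate. By skew-adjointness, the first term on the right contributes only $\mathcal C$. The second contributes at most $b\lambda\|\chi\partial_y^{k+1}\bar w\|$.

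For the third, let $B'=bJ^2$, so that $|w_y|\le B'$. On an interval $I\subset[-\lambda,\lambda]$, the Gagliardo--Nirenberg inequality gives
\[
\|[\partial_y^k,w]w_y\|_{L^2(I)}\le C_kB'\big(\|\partial_y^kw\|_{L^2(I)}+B'|I|^{\frac32-k}\big).
\]
Apply this on a dyadic decomposition of $(-\lambda,\lambda)$ toward its endpoints. On each piece, $\chi$ is comparable to $(|I|/\lambda)^{k+2}$. Summing the squares proves \eqref{energy}.

For $\eps=0$, integrate by parts $k$ times in $\mathcal C$. For $|y|\le\lambda$ the resulting kernel satisfies
\[
\Big|\partial_{y'}^k\frac{\chi(y)-\chi(y')}{y-y'}\Big|\le C_k(\lambda+|y'|)^{-k-1},
\]
which gives the first bound on $\mathcal C$. For $\eps>0$, split $v$ by a cutoff supported in $(-2\lambda,2\lambda)$ and equal to $1$ for $|y|\le3\lambda/2$. The far part is treated in the same way. In the near part, integrate by parts once. Uniformly in $\eps$, the function $x\kappa_\eps(x)$ is bounded and its derivative is bounded in $L^1$. So Schur's test gives the second bound. \qed

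\end{document}
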